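\documentclass[10pt,leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Question}{Question}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\begin{document}
\title{A universal sharp Sobolev inequality\\ involving the mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(M,g)$ be a closed Riemannian manifold with positive Yamabe constant, which is either of dimension $3\le n\le5$ or locally conformally flat. Let $G$ be the Green's function of the conformal Laplacian and let $m$ be its mass. We prove that
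\[
\iint G(x,y)f(x)f(y)\le K^2\|f\|_{L^{2n/(n+2)}}^2+A\Big(\int_M\sqrt m\,|f|\,dv_g\Big)^2 ,
\]
where $K$ is the best Sobolev constant of $\R^n$ and $A$ depends {\em on the dimension only}. For $n\ge4$ it follows that
\[
\|u\|_{L^{2n/(n-2)}}^2\le K^2\int_M\Big\{|\nabla u|^2+\frac{n-2}{4(n-1)}R_gu^2\Big\}dv_g+A'\int_M m^{\frac2{n-2}}u^2\,dv_g ,
\]
with $A'=A'(n)$. All terms are conformally invariant. No bound on curvature, volume, injectivity radius or topology is assumed, and $M$ need not be spin. This answers a question of Li and Ricciardi.
\end{abstract}

\noindent{\sc key words:} sharp Sobolev inequality, positive mass theorem, Yamabe problem

\setcounter{section}{-1}
\section{Introduction}

Let $n\ge3$, and set
\[
2^*=\frac{2n}{n-2},\qquad q=\frac{2n}{n+2},\qquad p=\frac{n+2}{n-2},\qquad c(n)=\frac{n-2}{4(n-1)} .
\]
Aubin~\cite{Au} and Talenti~\cite{Ta} found the least constant $K$ such that $\|u\|_{2^*}\le K\|\nabla u\|_2$ on $\R^n$. The extremal functions are the bubbles
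\begin{equation}\label{bubble}
U(z)=H\big(1+\rho^{-2}|z-z_0|^2\big)^{-\frac{n-2}2},\qquad H\in\R,\ \rho>0,\ z_0\in\R^n .
\end{equation}
The dual statement is the sharp Hardy--Littlewood--Sobolev inequality for the Newtonian kernel, see Lieb~\cite{Lieb}.

Hebey and Vaugon~\cite{HV} showed that the same constant $K$ works on every closed manifold, at the price of a lower order term. Li and Ricciardi~\cite{LR} then isolated the role of the scalar curvature. Write
\[
L_g=-\Delta_g+c(n)R_g,\qquad E(u)=\int_M\{|\nabla u|^2+c(n)R_gu^2\}\,dv_g .
\]
They proved that
\begin{equation}\label{LR}
\|u\|_{2^*}^2\le K^2E(u)+A(M,g)\,\|u\|_r^2 ,
\end{equation}
with $r=q$ if $n\ge6$, and with $r=1$ if $g$ is locally conformally flat. The constant $A(M,g)$ comes from a blowup argument, which does not relate it to the geometry. They asked \cite[Question 0.1]{LR} whether Sobolev inequalities involving {\em global} geometric quantities exist in dimensions $3\le n\le5$ and in the locally conformally flat case, and they suggested the mass as a candidate.

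We call $(M,g)$ {\em admissible} if it is smooth, closed and connected, its Yamabe constant $Y(M,g)=\inf E(u)/\|u\|_{2^*}^2$ is positive, and either $3\le n\le5$ or $g$ is locally conformally flat. Then $L_g$ has a positive Green's function $G$, normalized by $L_gG(P,\cdot)=\delta_P$. After a conformal change with factor $1$ at $P$, it has in conformal normal coordinates the expansion
\[
G(P,x)=\frac{|x|^{2-n}}{(n-2)|S^{n-1}|}+m(P)+o(1),
\]
see \cite{Sc,LP}. The function $m$ is the {\em mass}. It is nonnegative by the positive mass theorem. When $g$ is replaced by $\varphi^{4/(n-2)}g$, it becomes $\varphi^{-2}m$; see Habermann and Jost~\cite{HJ} and Habermann~\cite{Ha}.

Schoen's test functions~\cite{Sc} show that the mass obstructs the Euclidean inequality for highly concentrated functions. We prove that it accounts for the entire obstruction, at all scales and on all admissible manifolds at once.

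\paragraph{Statement of the main results}

\begin{Theorem}[Main Result]\label{main}
There is a constant $A>0$, depending only on $n$, with the following property. Let $(M,g)$ be admissible. Then for every $u\in H^1(M)$
\begin{equation}\label{primal}
\min_{t\ge0}\Big\{K^{-2}\big\|(|u|-t\sqrt m)_+\big\|_{2^*}^2+\frac{t^2}A\Big\}\le E(u).
\end{equation}
Moreover, for every $f\in L^q(M)$
\begin{equation}\label{dual}
\iint_{M\times M}G(x,y)f(x)f(y)\,dv_g\,dv_g\le K^2\|f\|_q^2+A\Big(\int_M\sqrt m\,|f|\,dv_g\Big)^2,
\end{equation}
and for every $u\in H^1(M)$ with $\|u\|_{2^*}=1$
\begin{equation}\label{sobolev}
1\le K^2E(u)+AK^{-2}\Big(\int_M\sqrt m\,|u|^p\,dv_g\Big)^2 .
\end{equation}
\end{Theorem}

Each term is unchanged when $(g,u,f)$ is replaced by $(\varphi^{4/(n-2)}g,\varphi^{-1}u,\varphi^{-p}f)$.

\begin{Remark}[Sharpness]
Schoen's test functions $u_\lambda$, concentrated at scale $\lambda^{-1}$ at $P$ and normalized in $L^{2^*}$, satisfy
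\[
K^2E(u_\lambda)\le1-(c\,m(P)+o(1))\lambda^{2-n},
\]
with $c=c_n>0$, see \cite{Sc,LP}. Furthermore, $\lambda^{(n-2)/2}u_\lambda^p\,dv_g$ tends to a dimensional multiple of $\delta_P$. Hence the coefficient $K^2$ in \eqref{sobolev} cannot be lowered. Also, if \eqref{sobolev} holds with a continuous function $m'\ge0$ in place of $m$, then $m'\ge c'_n\,m$ everywhere. We do not determine the best value of $A$.
\end{Remark}

For $n\ge4$ the mass can be placed in the potential.

\begin{Theorem}\label{potential}
Let $n\ge4$. There is $A'=A'(n)$ such that, on every admissible $(M,g)$,
\[
\|u\|_{2^*}^2\le K^2E(u)+A'\int_Mm^{\frac2{n-2}}u^2\,dv_g\qquad\forall u\in H^1(M).
\]
\end{Theorem}

When $m>0$, the canonical metric $m^{2/(n-2)}g$ of Habermann and Jost has mass $1$. For this metric, \eqref{LR} therefore holds with $r=2$ and with a constant which does not depend on the manifold.

Since $Y(M,g)^{-1}$ is the norm of the quadratic form of $G$ on $L^q$, H\"older's inequality and \eqref{dual} give a quantitative form of the positive mass theorem.

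\begin{Corollary}
Every admissible $(M,g)$ satisfies
\[
\frac1{Y(M,g)}-\frac1{Y(S^n)}\le A\Big(\int_Mm^{\frac n{n-2}}\,dv_g\Big)^{\frac{n-2}n} .
\]
\end{Corollary}

The geometric input is the following result, valid in every dimension. By an asymptotically flat manifold we mean a complete connected manifold without boundary, with one end, asymptotically flat of order greater than $(n-2)/2$, and with integrable scalar curvature.

\begin{Theorem}\label{AF}
Let $(N,h)$ be asymptotically flat, with $R_h\ge0$ and ADM mass $\mu$. There exists $\zeta\in D^{1,2}(N)$ such that $0\le\zeta\le1$, $\int_N|\nabla\zeta|^2\,dv_h\le C(n)\mu$, and
\begin{equation}\label{AFineq}
K^{-2}\|w\|_{L^{2^*}(\{\zeta<1\})}^2\le\int_N|\nabla w|^2\,dv_h+C(n)\,\mu\,\|w\|_\infty^2
\end{equation}
for all bounded $w\in D^{1,2}(N)$.
\end{Theorem}

Some exceptional set is needed, since a thin neck of small mass may hide a large volume.

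Manifolds of small ADM mass are known to be nearly Euclidean outside a small set. This was proved for $n=3$ by Dong and Song~\cite{DS}, using the harmonic coordinates of Bray, Kazaras, Khuri and Stern~\cite{BKKS}. It was proved in all dimensions by Wang and Zhang~\cite{WZ}, who obtain Hessian estimates from minimal graphs and the identity of Schoen and Yau~\cite{SY2}. Section~\ref{secenergy} rests on that same mechanism, and we claim no novelty for it. The new points are the exact constant with an error {\em linear} in $\mu$ in \eqref{AFineq}, and the passage to Theorem~\ref{main}, which has no exceptional set. A different relation between the mass and the Yamabe constant, for metrics which are flat near the pole, is studied by Hermann and Humbert~\cite{HH}.

Our results do not cover manifolds of dimension $n\ge6$ which are not locally conformally flat. For these the mass is in general undefined.

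\begin{Question}
Is there an inequality with a dimensional constant in that case, involving both the Weyl tensor and a global quantity?
\end{Question}

\paragraph{Outline of the proofs}
We first derive the other inequalities on $M$ from \eqref{primal}. For $\Lambda>0$, $u\in H^1(M)$ and $0\le f\in L^q(M)$, set
\begin{gather*}
\cN_\Lambda(u)^2=\min_{t\ge0}\Big\{K^{-2}\|(u-t\sqrt m)_+\|_{2^*}^2+\frac{t^2}\Lambda\Big\},\\
\beta(f)=\int_M\sqrt m\,f\,dv_g,\qquad\cG(f)=\int_Mf\,L_g^{-1}f\,dv_g .
\end{gather*}
Since $u\le(u-t\sqrt m)_++t\sqrt m$, the H\"older and Cauchy--Schwarz inequalities give
\begin{equation}\label{CS}
\int_Mfu\,dv_g\le\big(K^2\|f\|_q^2+\Lambda\beta(f)^2\big)^{1/2}\cN_\Lambda(u).
\end{equation}
Let $\ell_\Lambda=\inf\{E(u):\cN_\Lambda(u)=1\}$, so that $\ell_\Lambda\ge K^2Y(M,g)>0$. Taking $u=L_g^{-1}f$ in \eqref{CS}, we get
\begin{equation}\label{dualell}
\ell_\Lambda\,\cG(f)\le K^2\|f\|_q^2+\Lambda\beta(f)^2\qquad\forall f\ge0 .
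\end{equation}
Inequality \eqref{primal} says that $\ell_A\ge1$. Since $G>0$, it implies \eqref{dual}.

\begin{proof}[Proof of \eqref{sobolev} and of Theorem \ref{potential}, given \eqref{primal}]
Let $\|u\|_{2^*}=1$, $d\nu=|u|^{2^*}dv_g$ and $s=\sqrt m/|u|$. Let $t$ realize the minimum in \eqref{primal}. We have
\[
\|(|u|-t\sqrt m)_+\|_{2^*}\ge\int(1-ts)_+\,d\nu=1-\int\min(1,ts)\,d\nu ,
\]
and therefore
\begin{equation}\label{deficit}
1-K^2E(u)\le2\int\min(1,ts)\,d\nu-K^2t^2/A .
\end{equation}
The right hand side is at most $AK^{-2}(\int s\,d\nu)^2$, which is \eqref{sobolev}.

Now let $n\ge4$, $\theta=4/(n-2)$ and $I=\int m^{2/(n-2)}u^2\,dv_g=\int s^\theta d\nu$. We may assume $I\le1$ and $K^2E(u)\le1$, so that $t^2\le AK^{-2}$. If $n\ge6$, then $\theta\le1$ and \eqref{deficit} is at most $2t^\theta I$. If $n=4,5$, then $1\le\theta\le2$ and $(\int s\,d\nu)^2\le I^{2/\theta}\le I$.
\end{proof}

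It remains to show that $\ell_\Lambda\ge1$ for some $\Lambda=\Lambda(n)$. In {\em Section~\ref{secprel}} we see that otherwise there is a minimizer $u$. There is no compactness of the metrics, so a blowup analysis is not available. Instead, we choose a point $P$ where $m/u^2$ is small, and we send it to infinity by means of $G(P,\cdot)$. This gives an asymptotically flat manifold of small mass, on which $u$ becomes superharmonic.

In {\em Section~\ref{secenergy}} we construct coordinates on such a manifold, in which the metric has small Dirichlet energy. In {\em Section~\ref{seclower}} we prove Theorem~\ref{AF}. A direct comparison with the flat metric would give an error of order $\sqrt\mu$. To reach order $\mu$, we reduce to bubbles by the Bianchi--Egnell inequality. On a bubble, the first variation of the Sobolev quotient is the linearized scalar curvature.

In {\em Section~\ref{secunif}} we deduce that $\ell_\Lambda$ is bounded below by a dimensional constant. In {\em Section~\ref{secproof}} this crude inequality is fed into a De Giorgi iteration, which controls the large values of the minimizer and recovers the exact constant.

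\paragraph{Notation}
The letters $C$, $C_i$, $c$ denote positive constants depending only on $n$. We write $D^{1,2}(N)$ for the completion of $C_c^\infty(N)$ in the norm $\|\nabla w\|_2$. The coordinates on the end of $N$ are $y=(y^i)$, and $r=|y|$. Sets such as $\{r\le L\}$ are understood to contain the compact part of $N$. The metric $(1+\frac\mu2r^{2-n})^{4/(n-2)}\delta$ has mass $\mu$.

\section{Preliminaries}\label{secprel}

We use the following known results.
\begin{itemize}
\item[(F1)] If $X$ is a closed $n$-manifold, then $T^n\#X$ has no metric of positive scalar curvature. For $n\le7$ this is due to Schoen and Yau~\cite{SY1}. For general $n$ see \cite{SY4} and \cite[Theorem A]{BZ}; see also \cite{BW}. If $X$ is not orientable, pass to the orientation cover. The positive mass theorem is a consequence \cite{Lo}.
\item[(F2)] Let $(N,h)$ be asymptotically flat with $R_h\ge0$. Then there are metrics $h_i$ with $R_{h_i}\ge0$ and $(1-\frac1i)h\le h_i\le(1+\frac1i)h$, whose masses converge to that of $h$, and which are {\em harmonically flat}. This means that $h_i=\Phi^{4/(n-2)}\delta$ outside a compact set, with $\Phi$ harmonic and $\Phi\to1$. See \cite{SY3,BLee}.
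\item[(F3)] If $(M,g)$ is admissible, then $m$ is continuous \cite{Ha}. For $a>0$, the metric $(aG(P,\cdot))^{4/(n-2)}g$ on $M\setminus\{P\}$ is scalar flat and asymptotically flat. Its ADM mass is a positive dimensional multiple of $a^2m(P)$ \cite{LP}.
\item[(F4)] For every $V\in D^{1,2}(\R^n)$ there is a bubble $U$ such that
\[
\|\nabla(V-U)\|_2^2\le C\big(\|\nabla V\|_2^2-K^{-2}\|V\|_{2^*}^2\big).
\]
This is the theorem of Bianchi and Egnell~\cite{BE}.
\end{itemize}

\begin{Proposition}[Existence of a minimizer]\label{minimizer}
Suppose that $\ell=\ell_\Lambda<1$. Then there are $0\le f\in L^q(M)$ and $u=L_g^{-1}f>0$ such that
\begin{gather}
E(u)=\int_Mfu\,dv_g=1,\qquad K^2\|f\|_q^2+\Lambda\beta(f)^2=\ell,\label{norm}\\
f\le K^{-2p}\,\ell^p\,\|f\|_q^{1-p}\,u^p .\label{EL}
\end{gather}
\end{Proposition}

\begin{proof}
Write $\cN=\cN_\Lambda$. Let $\cN(u_j)=1$ and $E(u_j)\to\ell$. Along a subsequence, $u_j\to u_0$ weakly in $H^1$, strongly in $L^2$ and a.e., and $E(u_j-u_0)\to e\ge0$. Thus
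\[
\ell=E(u_0)+e\ge\ell\,\cN(u_0)^2+e .
\]
Let $t$ realize $\cN(u_0)$, and set $v=(u_0-t\sqrt m)_+$. By the Brezis--Lieb lemma~\cite{BL},
\[
\|(u_j-t\sqrt m)_+\|_{2^*}^{2^*}\le\|v\|_{2^*}^{2^*}+\|u_j-u_0\|_{2^*}^{2^*}+o(1).
\]
Aubin's almost sharp inequality~\cite{Au} gives $\limsup\|u_j-u_0\|_{2^*}^2\le K^2e$. Hence $1\le\cN(u_0)^2+e$, and so $e\le\ell e$. It follows that $e=0$, and that $u_0$ is a minimizer with $\cN(u_0)=1$.

We have $v\not\equiv0$. Otherwise $t>0$, and a slightly smaller $t$ would give a smaller value in the definition of $\cN(u_0)$. Put $F=K^{-2}\|v\|_{2^*}^{1-p}v^p$, so that $\|F\|_q=K^{-2}\|v\|_{2^*}$. Minimality in $t$ gives $t=\Lambda\beta(F)$, also when $t=0$. Consequently
\[
\int_MFu_0\,dv_g=K^{-2}\|v\|_{2^*}^2+t\beta(F)=1=K^2\|F\|_q^2+\Lambda\beta(F)^2 .
\]
By \eqref{CS}, we have $\ell(\int F\phi)^2\le E(\phi)$ for all $\phi\in H^1(M)$, with equality for $\phi=u_0$. Therefore $L_gu_0=\ell F$. Take $u=\ell^{-1/2}u_0$ and $f=\ell^{1/2}F$. Then \eqref{norm} holds. Finally, \eqref{EL} follows from $v\le\ell^{1/2}u$ and $\|v\|_{2^*}=K^2\ell^{-1/2}\|f\|_q$.
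\end{proof}

\section{Energy estimate}\label{secenergy}

\begin{Proposition}[Energy estimate]\label{coords}
Let $(N,h)$ be harmonically flat, with $R_h\ge0$ and mass $\mu$, and let $\mu'>\mu$. There are a smooth map $x:N\to\R^n$ and a locally Lipschitz function $b$ such that, setting $k=x^*\delta-h$, we have:
\begin{itemize}
\item[(i)] $b\ge|k|_h$ on $N$;
\item[(ii)] $x=y$ and $b=|k|_h$ outside a compact set;
\item[(iii)] $\displaystyle\int_{\{b<1/2\}}\big(|\nabla b|^2+|\nabla k|^2+R_h\big)\,dv_h\le C\mu'$.
\end{itemize}
\end{Proposition}

We work on a compactification, as in Lohkamp~\cite{Lo}. On the end we have $h=\Phi^{4/(n-2)}\delta$, with $\Phi=1+\frac\mu2r^{2-n}+O(r^{1-n})$. Fix a cutoff function $\eta$ which equals $1$ on $B_1$ and $0$ outside $B_2$. For large $L$, replace $\Phi$ by $1+\eta(y/L)(\Phi-1)$, and identify the opposite faces of the cube $[-4L,4L]^n$. This gives a closed manifold $(N_L,h_L)$ of the form $T^n\#X$. Its scalar curvature $R_L$ equals $R_h$ on $\{r\le L\}$, vanishes for $r\ge2L$, and satisfies
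\begin{equation}\label{RL}
|R_L|\le C\mu'L^{-n}\qquad\text{on }\{L\le r\le2L\}.
\end{equation}
By {\em rescaling} we mean dividing all lengths by $L$. After rescaling, $h_L$ converges smoothly to the flat metric on compact subsets of $T_*=(\R^n/8\mathbb Z^n)\setminus\{0\}$.

Extend $y^i$ to a smooth function on $N$. Its differential defines a closed $1$-form $\alpha^i$ on $N_L$.

\begin{Lemma}\label{graph}
There is a smooth form $\omega^i$ on $N_L$, cohomologous to $\alpha^i$, such that
\begin{equation}\label{MSE}
\dive\frac{\omega^i}{\sqrt{1+|\omega^i|^2}}=0 .
\end{equation}
After rescaling, $\omega^i\to dy^i$ in $C^\infty_{\rm loc}(T_*)$ as $L\to\infty$.
\end{Lemma}

\begin{proof}
By convexity, a closed form $\omega$ solving \eqref{MSE} minimizes the area $\int\sqrt{1+|\omega|^2}$ in its cohomology class. The graphs of its local primitives are minimal hypersurfaces of $N_L\times\R$.

An area bound yields local estimates of all orders. Indeed, by the monotonicity formula, every ambient ball of small fixed radius centered on the graph contains a definite amount of area. Hence the oscillation of a primitive over a small ball is bounded. The interior gradient estimate~\cite{Sp} then bounds $|\omega|$, and elliptic theory bounds its derivatives.

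Now apply the continuity method to the classes $\tau\alpha^i$, $0\le\tau\le1$. The linearized operator is elliptic and in divergence form, so it is invertible on functions of mean zero. Together with the above estimates, this proves existence.

After rescaling, comparison with $\alpha^i$ shows that the area is at most $8^n\sqrt2+o(1)$. By the same estimates, every sequence $L\to\infty$ has a subsequence along which $\omega^i$ converges in $C^\infty_{\rm loc}(T_*)$. The limit has area at most $8^n\sqrt2$, and it has the periods of $dy^i$. Integrating along coordinate circles, we see that its mean value is $dy^i$. The strict Jensen inequality forces it to equal $dy^i$.
\end{proof}

Let $\gamma_i=h_L+\omega^i\otimes\omega^i$ be the induced metric of the graphs, and let
\[
\mathrm{II}_i=(1+|\omega^i|^2)^{-1/2}\,\nabla\omega^i
\]
be their second fundamental form.

\begin{Lemma}\label{weight}
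For large $L$ there is a smooth function $\varphi_i>0$ on $N_L$ such that
\begin{equation}\label{hess}
\int_{N_L}\big\{|d\varphi_i|_{\gamma_i}^2+\big(|\mathrm{II}_i|_{\gamma_i}^2+(R_L)_+\big)\varphi_i^2\big\}\,dv_{\gamma_i}\le C\mu' .
\end{equation}
After rescaling, $\varphi_i\to1$ locally uniformly on $T_*$.
\end{Lemma}

\begin{proof}
We drop the index $i$ and compute in the metric $\gamma$. The function $\psi=(1+|\omega|^2)^{-1/2}$ is a Jacobi field:
\[
\Delta\psi+\big(|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu)\big)\psi=0 ,
\]
where $\nu$ is the unit normal. The Gauss equation then gives the Schoen--Yau identity
\[
R_\gamma=R_L+|\mathrm{II}|^2+2\psi^{-1}\Delta\psi .
\]
Let $\varphi>0$ be a first eigenfunction of $-c(n)^{-1}\Delta+R_\gamma$, normalized so that its maximum on $\{L\le r\le2L\}$ is $1$. By (F1), its eigenvalue $\lambda$ is nonpositive. Integration by parts gives $\int\varphi^2\psi^{-1}\Delta\psi\ge-\int|d\varphi|^2$. Since $c(n)^{-1}>4$, we obtain
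\[
0\ge\lambda\int\varphi^2\,dv_\gamma\ge\int\big\{2|d\varphi|^2+(R_L+|\mathrm{II}|^2)\varphi^2\big\}\,dv_\gamma .
\]
By Lemma~\ref{graph}, the $\gamma$-volume of $\{L\le r\le2L\}$ is at most $CL^n$. Thus \eqref{RL} gives \eqref{hess}, and also $|\lambda|\le C\mu'L^{-n}$.

After rescaling, $\gamma$ tends to a flat metric on $T_*$, and $\lambda$ tends to $0$. By the Harnack inequality and elliptic estimates, $\varphi$ subconverges in $C^1_{\rm loc}(T_*)$. Its rescaled Dirichlet energy is $O(L^{2-n})$, so the limit is the constant $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{coords}]
On $\{r\le L\}$ we have $h_L=h$ and $\omega^i=d\tilde x^i$ for some functions $\tilde x^i$. Let $\mathcal A=\{L/2\le r\le L\}$, and let $\partial$ denote derivatives in $y$. The Christoffel symbols of $h$ are $O(L^{1-n})$ on $\mathcal A$. For large $L$, the two lemmas therefore give
\[
\int_{\mathcal A}\big(|\partial^2\tilde x|^2+|\partial\varphi_i|^2\big)\,dy\le C\mu' .
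\]
Compose $\tilde x$ with an affine map, so that $\tilde x-y$ and $\partial(\tilde x-y)$ have mean zero on $\mathcal A$. Multiply $\varphi_i$ by a constant, so that it has mean $1$ there. As $L\to\infty$, the linear part of the affine map tends to the identity, and the constants tend to $1$. Hence $|\partial(\tilde x-y)|+L^{-1}|\tilde x-y|\to0$ uniformly on $\mathcal A$. By the Poincar\'e inequality,
\[
\int_{\mathcal A}\big(L^{-2}|\partial(\tilde x-y)|^2+L^{-4}|\tilde x-y|^2+L^{-2}|\varphi_i-1|^2\big)\,dy\le C\mu' .
\]
Let $\eta_L=\eta(2y/L)$ on the end, extended by $1$ to the rest of $N$. Set
\[
x=\eta_L\tilde x+(1-\eta_L)y,\qquad b=|k|_h+\eta_L\sum_i|\varphi_i-1| .
\]
Properties (i) and (ii) are clear. For (iii), note that $|\nabla k|\le C|dx||\nabla^2x|$.

On $\{r\le L/2\}\cap\{b<1/2\}$ we have $|dx|+|\omega^i|\le C$ and $\varphi_i\ge1/2$. Hence $\gamma_i$ is uniformly equivalent to $h$ there, $|\nabla^2x|\le C\sum_i|\mathrm{II}_i|$, and \eqref{hess} applies. The contribution of $\mathcal A$ is controlled by the two integral estimates above. The contribution of $\{r\ge L\}$ is $O(L^{2-n})$. It suffices to fix $L$ large.
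\end{proof}

\section{Lower bound for the energy and proof of Theorem \ref{AF}}\label{seclower}

We first let $(N,h)$, $x$, $b$ be as in Proposition~\ref{coords}, and prove Theorem~\ref{AF} with $\mu'$ in place of $\mu$. By scaling we may assume that $\mu'=1$.

On $\{b<1/2\}$ the map $x$ is a local diffeomorphism, and $x^*\delta$ is a flat metric. We denote its connection by $D$ and its volume element by $dx$. We write $h=x^*\delta+\kappa$. Since $|D-\nabla|\le C|\nabla k|$, we have $|\kappa|\le Cb$ and $|D\kappa|\le C|\nabla k|$.

The map $x$ is proper, but it need not be injective. If $v$ is supported in $\{b\le1/4\}$, let $Sv(z)$ be the finite sum of the values of $v$ on $x^{-1}(z)$. Then $\int_{\R^n}Sv=\int v\,dx$. Let $v$ be locally Lipschitz, and let $V(z)$ be the $\ell^s$ norm of $v$ on the fiber $x^{-1}(z)$, where $2\le s\le\infty$. Then $V$ is locally Lipschitz, and
\begin{equation}\label{push}
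|DV|^2\le S\big(|Dv|^2\big)\qquad\text{a.e.}
\end{equation}
Take $s=2^*$ and $v=\min\{b,(\frac14-b)_+\}$. The Euclidean Sobolev inequality for $V$, together with (iii), gives
\begin{equation}\label{bL}
\int_{\{b\le1/8\}}\big(b^{2^*}+|Db|^2+|D\kappa|^2+R_h\big)\,dx\le C .
\end{equation}

Let $0<\eps<1/16$ be a dimensional constant, to be fixed below. In this section $C_0$ and $C_1$ denote constants which are {\em independent of $\eps$}, while $C$ may depend on $\eps$. Set
\[
\zeta=\min(b/\eps,1),\qquad\vartheta=\tfrac\pi2\min\{(b/\eps-1)_+,1\},\qquad\chi=\cos\vartheta .
\]
Then $\zeta\in D^{1,2}(N)$ and $\int(|\nabla\zeta|^2+|\nabla\vartheta|^2)\,dv_h\le C$. Moreover $\chi=1$ on $\{\zeta<1\}$, and $\chi$ is supported in $N_0=\{b\le2\eps\}$.

\begin{Lemma}\label{sheet}
We have $\int|D\chi|\,dx\le C$. There is a Borel set $B\subset\R^n$ such that, with $N_B=N_0\cap x^{-1}(B)$,
\[
|B|+\vol(N_B)\le C .
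\]
Moreover $\chi=1$ on $N_0\setminus N_B$, and $x$ maps this set bijectively onto $\Omega=\R^n\setminus B$.
\end{Lemma}

\begin{proof}
By \eqref{bL}, the set $\cT=\{\eps\le b\le2\eps\}$ has volume at most $C$. The first claim follows by the Cauchy--Schwarz inequality. The function $d=S\chi$ equals $1$ near infinity, and $\int|Dd|\le C$. Hence $\|d-1\|_{n/(n-1)}\le C$.

Let $B=x(\cT)\cup\{d\ne1\}$. Outside $x(\cT)$, the function $d$ counts the preimages in $N_0$, so it is an integer. Therefore $|B|\le C$, and $\vol(N_B)\le C(\vol(\cT)+\int_Bd)\le C$. The last assertion holds by the definition of $B$.
\end{proof}

We identify $N_0\setminus N_B$ with $\Omega$. Define a symmetric matrix field $\Theta$ and a function $j$ on $\Omega$ by
\[
|\nabla v|_h^2\,dv_h=\big(|Dv|^2+\Theta(Dv,Dv)\big)dx,\qquad dv_h=(1+j)\,dx .
\]
Extend them by zero to $B$. On $\Omega$ we have
\begin{equation}\label{expand}
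\Theta=-\kappa+\tfrac12(\tr\kappa)\delta+O(|\kappa|^2),\qquad j=\tfrac12\tr\kappa+O(|\kappa|^2).
\end{equation}
In particular $|\Theta|+|j|\le C_0\eps$ and $\|\Theta\|_{2^*}+\|j\|_{2^*}\le C$. For $0\ne V\in D^{1,2}(\R^n)$, let
\[
J(V)=\int_{\R^n}\Theta(DV,DV)-\frac2{2^*}K^{-2}\|V\|_{2^*}^{2-2^*}\int_{\R^n}j\,|V|^{2^*} .
\]

\begin{Lemma}[Cancellation on bubbles]\label{cancel}
Let $U$ be as in \eqref{bubble}, with $0<|H|\le2^{n/2}$ and $\rho\ge1$. Then $|J(U)|\le C$.
\end{Lemma}

\begin{proof}
Such bubbles satisfy
\begin{equation}\label{Ubounds}
\|U\|_{C^2(\R^n)}+\|DU\|_n+\|U\Delta U\|_{n/2}\le C_0 .
\end{equation}
They also solve $-\Delta U=K^{-2}\|U\|_{2^*}^{2-2^*}|U|^{2^*-2}U$. The quadratic terms in \eqref{expand} contribute $O(1)$ to $J(U)$, by \eqref{bL}, \eqref{Ubounds} and H\"older's inequality. Hence
\[
J(U)=\int_\Omega\Big\langle\kappa,\,-DU\otimes DU+\Big(\frac12|DU|^2+\frac1{2^*}U\Delta U\Big)\delta\Big\rangle\,dx+O(1).
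\]
Let $F=U^2$. The tensor paired with $\kappa$ equals $c(n)(\Delta F\,\delta-D^2F)$. Indeed, both have trace $\frac{n-2}4\Delta F$. Their trace-free parts agree because $UD^2U-\frac n{n-2}DU\otimes DU$ is a multiple of $\delta$.

We now regard $F$ as a function on $N$, by composing it with $x$. By Lemma~\ref{sheet}, we may replace the integral over $\Omega$ by the integral against $\chi\,dx$, with an error $O(1)$. Integrating by parts and using $\int|D\chi|\,dx\le C$, we find
\begin{equation}\label{JU}
J(U)=c(n)\int\chi\,\langle\dive\kappa-D\tr\kappa,\,DF\rangle\,dx+O(1).
\end{equation}
There are no boundary terms, here or below, since $\kappa=O(r^{2-n})$ and $F=O(r^{4-2n})$, with corresponding decay of derivatives.

The expression of the scalar curvature in terms of the tensor $\nabla-D$ has the form
\[
R_h\,dv_h=\big(\dive\Xi+O(|D\kappa|^2)\big)dx,\qquad\Xi=\dive\kappa-D\tr\kappa+O(|\kappa||D\kappa|).
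\]
Multiply by $\chi F$ and integrate by parts. The absolute value of the integral in \eqref{JU} is then at most
\[
C\int_{N_0}\big(R_h+|D\kappa|^2+|D\kappa||D\chi|+|\kappa||D\kappa||DF|\big)\,dx .
\]
By \eqref{Ubounds} and Lemma~\ref{sheet}, $\|DF\|_{L^n(N_0)}\le C$. So this quantity is bounded, by \eqref{bL} and H\"older's inequality.
\end{proof}

\begin{Proposition}[Lower bound for the energy]\label{lower}
Let $w$ be Lipschitz with compact support and $0\le w\le1$, and let $v=\chi w$. If $\eps=\eps(n)$ is small, then
\[
Q:=\int_N|\nabla v|^2\,dv_h-K^{-2}\|v\|_{L^{2^*}(N,h)}^2\ge-C .
\]
\end{Proposition}

\begin{proof}
We may assume $v\not\equiv0$. Let $V(z)$ be the maximum of $v$ on $x^{-1}(z)$. Then $0\le V\le1$, and $V=v$ on $\Omega$. Consider
\begin{align*}
\cD&=\int|Dv|^2dx-K^{-2}\|V\|_{2^*}^2\\
&=\Big(\int_{N_B}|Dv|^2dx-\int_B|DV|^2\Big)+\Big(\|DV\|_2^2-K^{-2}\|V\|_{2^*}^2\Big).
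\end{align*}
Both brackets are nonnegative, by \eqref{push} and the Sobolev inequality. Therefore
\[
\int_N|\nabla v|^2dv_h\ge\int|Dv|^2dx+\int\Theta(DV,DV)-C_0\eps\Big(\cD+\int_B|DV|^2\Big).
\]
By Lemma~\ref{sheet} and the concavity of $\tau\mapsto\tau^{2/2^*}$,
\[
\|v\|_{L^{2^*}(N,h)}^2\le\Big(\int(1+j)V^{2^*}\Big)^{2/2^*}+C\le\|V\|_{2^*}^2+\frac2{2^*}\|V\|_{2^*}^{2-2^*}\int jV^{2^*}+C .
\]
Combining these two estimates,
\begin{equation}\label{Q}
Q\ge(1-C_0\eps)\cD-C_0\eps\int_B|DV|^2+J(V)-C .
\end{equation}
By (F4) there is a bubble $U$ with $X:=\|D(V-U)\|_2^2\le C_0\cD$. Put $\sigma=\|U\|_{2^*}$, and note that $\sigma^2$ is a dimensional multiple of $H^2\rho^{n-2}$. Let $C_1$ be a large dimensional constant.

{\em Case 1: $\sigma^2\le C_1(X+1)$.} Then $\|DV\|_2^2\le C_0(\cD+1)$. Since $|J(V)|\le C_0\eps\|DV\|_2^2$, inequality \eqref{Q} gives $Q\ge(1-C_0\eps)\cD-C$.

{\em Case 2: $\sigma^2>C_1(X+1)$.} For large $C_1$ we have $\|V-U\|_{2^*}\le K\sqrt X\le\sigma/2$. We also have $|H|\le2^{n/2}$. Otherwise $|U|\ge2$ on $B_\rho(z_0)$, so that $|U-V|\ge|U|/2$ there and $\sigma\le C_0\|U-V\|_{2^*}$, which is impossible for large $C_1$. As $\sigma^2>C_1$, it follows that $\rho\ge1$. Thus \eqref{Ubounds} and Lemma~\ref{cancel} apply. In particular, $\int_B|DV|^2\le2X+C$.

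By H\"older's inequality and \eqref{Ubounds},
\begin{align*}
\Big|\int\Theta(DV,DV)-\int\Theta(DU,DU)\Big|&\le2\|\Theta\|_{2^*}\|DU\|_n\sqrt X+C_0\eps X,\\
\int|j|\,\big|V^{2^*}-|U|^{2^*}\big|&\le C_0\int|j|\big(|U|^{p}|V-U|+|V-U|^{2^*}\big)\\
&\le\sigma^{2^*-2}\big(C\sqrt X+C_0\eps X\big),\\
\big|\|V\|_{2^*}^{2-2^*}-\sigma^{2-2^*}\big|\int|j||U|^{2^*}&\le C_0\sigma^{-p}\sqrt X\,\|j\|_{2^*}\|U\|_\infty\sigma^{p}\le C\sqrt X .
\end{align*}
Hence $|J(V)-J(U)|\le C\sqrt X+C_0\eps X$. Now \eqref{Q} gives
\[
Q\ge(1-C_0\eps)\cD-C\sqrt{\cD}-C .
\]

In both cases it suffices to fix $\eps$ so that $C_0\eps\le1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AF}]
Let $w$ be as in Proposition~\ref{lower}. We have
\[
|\nabla(w\cos\vartheta)|^2+|\nabla(w\sin\vartheta)|^2=|\nabla w|^2+w^2|\nabla\vartheta|^2 ,
\]
so $\int|\nabla v|^2\le\int|\nabla w|^2+C$. Since $\chi=1$ on $\{\zeta<1\}$, this proves \eqref{AFineq} for such $w$, with $\mu'$ in place of $\mu$. It extends to all bounded $w\in D^{1,2}(N)$ by homogeneity, by passing to $|w|$, and by approximation.

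For a general $(N,h)$, take $h_i$ as in (F2), with masses $\mu_i$, and let $\mu_i'=\mu_i+1/i$. The corresponding functions $\zeta_i$ are bounded in $D^{1,2}(N)$. A subsequence converges weakly and a.e.\ to some $\zeta_\infty$ with $\int|\nabla\zeta_\infty|^2\le C\mu$. Set $\zeta=\min(2\zeta_\infty,1)$. At almost every point of $\{\zeta<1\}$ we have $\zeta_i<1$ for large $i$. Hence \eqref{AFineq} follows from Fatou's lemma.
\end{proof}

\section{Uniform estimate}\label{secunif}

Let $(M,g)$ be admissible, let $\Lambda\ge1$, and suppose that $\ell=\ell_\Lambda<1$. Take $u$ and $f$ from Proposition~\ref{minimizer}, and write $\beta=\beta(f)$. By \eqref{norm},
\begin{equation}\label{small}
\beta^2\le\Lambda^{-1},\qquad K\|f\|_q\le1 .
\end{equation}
Since $\int_M(\beta u-\sqrt m)f\,dv_g=0$, there is a point $P$ such that
\[
0<u(P)=\int_MG(P,\cdot)f\,dv_g<\infty,\qquad\sqrt{m(P)}\le\beta\,u(P).
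\]
Set
\[
\phi=\frac{G(P,\cdot)}{u(P)},\qquad N=M\setminus\{P\},\qquad h=\phi^{\frac4{n-2}}g,\qquad w=\frac u\phi .
\]
By (F3), $(N,h)$ is scalar flat and asymptotically flat, with mass $\mu\le C\beta^2$. Division by $\phi$ is an isometry from $(H^1(M),E)$ onto $D^{1,2}(N)$.

From now on we write $f$ for $\phi^{-p}f$, and we integrate with respect to $dv_h$. The quantities $\|\cdot\|_q$ and $\cG$ are not affected by this change, nor is \eqref{EL}, with $w$ in place of $u$. We have
\begin{equation}\label{weq}
-\Delta_hw=f\ge0,\qquad\int f=1,\qquad\int fw=\int|\nabla w|^2=1 .
\end{equation}

Let $\zeta$ be given by Theorem~\ref{AF}. Put $Z=\{\zeta=1\}$ and $w_\tau=\min(w,\tau)$.

\begin{Lemma}\label{trunc}
For all $\tau>0$ we have
\begin{gather}
K^{-2}\|w_\tau\|_{L^{2^*}(N\setminus Z)}^2\le\min(\tau,1)+C\beta^2\tau^2,\label{wt}\\
\int_Zf\le C\beta,\qquad\int_{Z\cap\{w\le\tau\}}fw\le C\beta^2\tau^2 .\label{onZ}
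\end{gather}
\end{Lemma}

\begin{proof}
By \eqref{weq}, $\int|\nabla w_\tau|^2=\int fw_\tau\le\min(\tau,1)$. So \eqref{wt} follows from \eqref{AFineq}.

The function $w$ is locally bounded away from zero. Testing \eqref{weq} with $\xi^2/w$, where $\xi\in C_c^\infty(N)$, gives $\int\xi^2f/w\le\int|\nabla\xi|^2$. By Fatou's lemma this extends to $\xi=\zeta$. Hence $\int_Zf/w\le C\beta^2$. The second estimate in \eqref{onZ} is immediate. The first follows from the Cauchy--Schwarz inequality and $\int fw=1$.
\end{proof}

Fix $\Lambda_0=\Lambda_0(n)\ge1$ so large that $\Lambda\ge\Lambda_0$ implies $\int_Zf\le1/4$, and assume $\Lambda\ge\Lambda_0$. Let $s>0$ be a median of $w$ for the probability measure $f\,dv_h$. Since $\int fw=1$, we have $s\le2$. Moreover,
\begin{equation}\label{median}
\int_{\{w\le s\}\setminus Z}f\ge\frac14,\qquad\int_{\{w\ge s\}\setminus Z}f\ge\frac14 .
\end{equation}
By \eqref{wt}, $\vol(\{w>\tau\}\setminus Z)\le C\tau^{-n/(n-2)}$ for $\tau\le2$. Therefore
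\[
\int_{\{w\le s\}\setminus Z}w^p\le C\int_0^s\tau^{p-1-\frac n{n-2}}\,d\tau=Cs^{\frac2{n-2}} .
\]
Together with \eqref{EL} and the first inequality in \eqref{median}, this gives
\begin{equation}\label{slower}
\ell^p\,\big(s\,\|f\|_q^{-2}\big)^{\frac2{n-2}}\ge c .
\end{equation}

\begin{Proposition}[Uniform estimate]\label{crude}
There is $C_2=C_2(n)$ such that, on every admissible $(M,g)$,
\[
\cG(f')\le C_2\big(\|f'\|_q^2+\beta(f')^2\big)\qquad\text{for all }0\le f'\in L^q(M).
\]
\end{Proposition}

\begin{proof}
By \eqref{dualell}, it suffices to show that $\ell_{\Lambda_0}\ge c$. We may assume $\ell_{\Lambda_0}<1$, and use the above with $\Lambda=\Lambda_0$. By \eqref{median} and \eqref{wt},
\[
\frac s4\le\int_{N\setminus Z}fw_s\le C\|f\|_q\sqrt s .
\]
Thus $s\le C\|f\|_q^2$, and \eqref{slower} gives $\ell_{\Lambda_0}\ge c$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secproof}

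We keep the setting of Section~\ref{secunif}, now with $\Lambda\ge\max(\Lambda_0,2C_2)$ and $\ell=\ell_\Lambda<1$. No constant below depends on $\Lambda$.

Since $\cG(f)=1$, Proposition~\ref{crude} and \eqref{small} give $\|f\|_q\ge c$. Hence \eqref{EL} and \eqref{slower} become $f\le Cw^p$ and $s\ge c$. As $q=1+1/p$, we obtain
\begin{equation}\label{fq}
f^q\le Cfw .
\end{equation}
We write $\gamma=2/q\in(1,2)$.

\begin{Lemma}[No splitting]\label{split}
For every $\eta>0$ there is $T\in[8,8e^{1/\eta}]$ such that
\[
\int_{\{w>T\}}f^q\le C\eta .
\]
\end{Lemma}

\begin{proof}
We have $\int_0^\infty\big(\int_{\{w>T\}}f\big)\,dT=\int fw=1$. So some $T$ in the given interval satisfies $T\int_{\{w>T\}}f\le\eta$. Write $f=f_1+f_2$, with $f_1=f\,1_{\{w\le T\}}$.

Let $v_1\in D^{1,2}(N)$ solve $-\Delta_hv_1=f_1$. Then $0\le v_1\le w$, so $f_1(v_1-T)_+=0$. Testing the equation with $(v_1-T)_+$, we find $v_1\le T$. Consequently
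\[
1=\cG(f)=\cG(f_1)+\cG(f_2)+2\int v_1f_2\le\cG(f_1)+\cG(f_2)+2\eta .
\]
Multiply by $\ell$, and apply \eqref{dualell} to $f_1$ and $f_2$. Using \eqref{norm} and $\beta(f_1)^2+\beta(f_2)^2\le\beta^2$, we get
\[
K^2\big(\|f\|_q^2-\|f_1\|_q^2-\|f_2\|_q^2\big)\le2\eta .
\]
In terms of $a_i=\int f_i^q$, this reads $(a_1+a_2)^\gamma-a_1^\gamma-a_2^\gamma\le C\eta$.

We claim that $a_1\ge c$. Indeed $\int_{\{w>8\}}f\le1/8$, so \eqref{median} and \eqref{wt} give
\[
\frac s8\le\int_{N\setminus Z}f_1w_s\le C\|f_1\|_q\sqrt s ,
\]
and we know that $s\ge c$. Also $a_2\le C$, by \eqref{small}. The function $a\mapsto(a_1+a)^\gamma-a_1^\gamma-a^\gamma$ vanishes at $0$, and by these bounds its derivative is at least $c$ on $[0,a_2]$. Hence $a_2\le C\eta$.
\end{proof}

\begin{Lemma}\label{tail}
There is $8\le T\le C$ such that $\displaystyle\int f\,(w-2T)_+\le C\beta^2$.
\end{Lemma}

\begin{proof}
Take $T$ from Lemma~\ref{split}, with $\eta$ to be chosen. For $i\ge0$ set
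\[
T_i=(2-2^{-i})T,\qquad b_i=\int_{\{w>T_i\}}f^q,\qquad e_i=\int f\,(w-T_i)_+ .
\]
By \eqref{weq}, $e_i=\int|\nabla(w-T_i)_+|^2$. Therefore
\[
e_i\le\cG\big(f\,1_{\{w>T_i\}}\big)^{1/2}e_i^{1/2},
\]
and Proposition~\ref{crude} gives
\begin{equation}\label{ei}
e_i\le C_2\big(b_i^\gamma+\beta^2\big).
\end{equation}
On $\{w>T_{i+1}\}$ we have $w\le2^{i+3}(w-T_i)$. By \eqref{fq}, it follows that
\[
b_{i+1}\le C2^ie_i\le C_32^i\big(b_i^\gamma+\beta^2\big),
\]
where $C_3$ does not depend on $\eta$ or $T$.

Suppose that $b_i^\gamma\ge\beta^2$ for all $i$. Then $b_{i+1}\le2C_32^ib_i^\gamma$. As $\gamma>1$, this recursion forces $b_i\to0$, provided that $b_0$ is smaller than a dimensional constant. We fix $\eta=\eta(n)$ so that this is the case.

In any event, then, $\inf_ib_i^\gamma\le\beta^2$. By \eqref{ei},
\[
\int f(w-2T)_+\le\inf_ie_i\le2C_2\beta^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
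With $T$ as in Lemma~\ref{tail}, write
\[
1=\int fw=\int f(w-2T)_++\int_Zfw_{2T}+\int_{N\setminus Z}fw_{2T} .
\]
The first term is at most $C\beta^2$. So is the second: on $\{w\le4T\}$ we use \eqref{onZ}, and on $\{w>4T\}$ we use $w_{2T}\le(w-2T)_+$. By H\"older's inequality and \eqref{wt}, the third term is at most $K\|f\|_q(1+C\beta^2)^{1/2}$.

In view of \eqref{small}, we obtain $1\le K\|f\|_q+C\beta^2$. Squaring,
\[
1\le K^2\|f\|_q^2+C_4\beta^2 ,
\]
with $C_4$ depending only on $n$. If $\Lambda\ge C_4$, then \eqref{norm} shows that the right hand side is at most $\ell<1$, a contradiction.

Therefore $\ell_A\ge1$ for $A=\max(\Lambda_0,2C_2,C_4)$, on every admissible manifold. Applied to $|u|$, this is \eqref{primal}. Inequalities \eqref{dual} and \eqref{sobolev} were deduced from it in the Introduction.
\end{proof}

\end{document}
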